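\documentclass[a4paper, 11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{Decomposition theorem for good moduli morphisms with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\setlist[enumerate]{label={\upshape(\roman*)}}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
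\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\GIT}{{/\!\!/}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Ce}{\mathrm{C}}
\newcommand{\Bun}{\mathcal{B}\mathrm{un}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\begin{abstract}
We prove that the decomposition theorem and the cohomological integrality theorem for a smooth symmetric quotient stack hold over $\bZ[1/N]$ for an explicit integer $N$, and hence modulo every prime not dividing $N$. The proof does not use weights. We also extend the torsion-freeness theorem of Atiyah and Bott to singular moduli spaces of bundles on a curve. For vector bundles of rank $n$ and degree $d$, the torsion in the intersection cohomology is killed by $\gcd(n,d)$, and outside three cases of low rank and genus this is its exact exponent. For principal bundles, there is no torsion at very good primes.
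\end{abstract}

\maketitle

\section{Main results}

All varieties and stacks are defined over $\bC$. Sheaves are taken in the analytic topology, and functors are derived.

\subsection*{Symmetric stacks}

Let $G$ be a connected reductive group with maximal torus $T$ and Weyl group $W$. Let $U$ be a smooth connected $G$-variety with a good quotient variety $X = U \GIT G$, so that
\[
h \colon \fX = [U/G] \to X
\]
is a good moduli space. For $x \in X$, let $G_x$ be the stabilizer of a point of the closed orbit over $x$. The normal space to this orbit is the sum of a trivial representation $\bA^s$ and a representation $V_x$ of $G_x$ with $V_x^{G_x}=0$. By Luna's slice theorem \cite{Lun73}, the $G$-variety $U$ is isomorphic, \'etale locally at $x$, to
\begin{equation}\label{eq:slice}
G \times^{G_x} (\bA^s \times V_x).
\end{equation}
The \textit{Luna strata} of $X$ are the connected components of the loci where the conjugacy class of $G_x$ is constant. In the chart $\bA^s \times V_x \GIT G_x$, the stratum through $x$ is $\bA^s \times \{0\}$.

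Let $A_x \subset G_x$ be a maximal torus and put $W_x = \Nm_{G_x}(A_x)/A_x$. The stack $\fX$ is \textit{symmetric} if, for every $x$, the multiset of weights of $A_x$ on $V_x$ is stable under $\chi \mapsto -\chi$.

\subsection*{Relevant strata}

Only finitely many subgroups of $T$ occur as the stabilizer $T_u$ of a point $u \in U$. Put
\[
N = |W| \cdot \mathrm{lcm} \{\, |\pi_0(T_u)| : u \in U \,\}, \qquad R_x = \H^{\bullet}(BA_x, \bZ[1/N]).
\]
Assume that $\fX$ is symmetric. We call the point $x$, and its Luna stratum, \textit{relevant} if $V_x^{A_x} = 0$. In this case, take a generic cocharacter $\mu$ of $A_x$ and set
\[
\varepsilon_x = \frac{\prod_{\langle \chi, \mu \rangle < 0} \chi}{\prod_{\langle \alpha, \mu \rangle < 0} \alpha},
\qquad
L_x = (\varepsilon_x R_x)^{W_x}.
\]
Here $\chi$ runs over the weights of $V_x$, with multiplicity, and $\alpha$ over the roots of $G_x^{\circ}$. The rational function $\varepsilon_x$ is independent of $\mu$ up to sign. By Lemma \ref{lem:primes}, $L_x$ is a graded submodule of $\H^{\bullet}(BG_x, \bZ[1/N])$. Along a relevant stratum $S$, these modules form a graded local system $\cL_S = \bigoplus_k \cL_S^k$.

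For a local system $\cL$ on $S$, we write $\IC(S, \cL)$ for the intersection complex on $\overline{S}$, normalized so that its restriction to $S$ is $\cL$ in degree zero.

\subsection*{Main theorem}

\begin{thm}\label{thm:main}
Let $\fX$ be symmetric, and let $\Lambda$ be either $\bZ[1/N]$ or a field in which $N$ is invertible. Then there is an isomorphism
\[
h_* \Lambda_{\fX} \cong \bigoplus_{S \text{ relevant}} \ \bigoplus_{k} \ \IC(S, \cL_S^k \otimes \Lambda)[-k].
\]
The monodromy group of $\cL_S$ is finite, of order dividing $|W|$. Over $\bZ[1/N]$, the stalks of the summands are free and concentrated in even degrees, and their formation commutes with Verdier duality and with passing to a field. In particular, the decomposition theorem for $h_* \bF_p$ holds for every prime $p \nmid N$.
\end{thm}

The summand with full support is the one that contains the intersection cohomology of $X$. For this summand we can say more, without inverting $|W|$. Let $C$ be a smooth projective curve of genus $g \geq 2$.
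\begin{itemize}
\item If $X$ is the moduli space of semistable vector bundles of rank $n$ and degree $d$ on $C$, then $\gcd(n,d)$ kills the torsion of $\IH^{\bullet}(X, \bZ)$. It is the exact exponent when $(n-1)(g-1) \geq 3$ (Theorem \ref{thm:vb}).
\item If $X$ is a moduli space of semistable $G$-bundles on $C$ and $p$ is very good for $G$, then $\IH^{\bullet}(X, \bZ_{(p)})$ is free and satisfies Poincar\'e duality. This set of primes is optimal, except possibly for $p=3$ in type $G_2$ (Theorem \ref{thm:G}).
\end{itemize}
For $\gcd(n,d)=1$, the space $X$ is smooth and the first statement is a theorem of Atiyah and Bott \cite[\S 9]{AB83}.

With rational coefficients, the decomposition theorem for good moduli morphisms is due to Kinjo \cite{Kin24}, without any symmetry assumption. For quivers, the summands were determined by Meinhardt--Reineke \cite{MR19} and Davison--Meinhardt \cite{DM20}. Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u{a}durariu \cite{BDIKP} determined them whenever each $V_x$ is an orthogonal representation of $G_x^{\circ}$. This is the smooth case of their cohomological integrality theorem. Hennecart \cite{Hen24} gave a decomposition for symmetric stacks in terms of BPS sheaves, and conjectured that these are intersection complexes. All these results rest on Hodge theory and concern coefficients of characteristic zero. With modular coefficients the decomposition theorem fails in general, even for proper maps \cite{JMW14}, and the exceptional primes can be very large \cite{Wil17}. We do not treat the singular stacks considered in \cite{BDIKP, Hen24}.

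\subsection*{Strategy of the proof}

Since purity is not available, we construct both the inclusion of each summand and a retraction onto it. The inclusion of $\IC_X$ comes from a bound on the costalks of $h_*\Lambda$. The retraction is its Verdier dual, taken on a single auxiliary orbifold that is proper over $X$. Hall induction then produces the other summands. It remains to see that nothing is left over. A further summand would give classes in $\H^{\bullet}(BG_x)$ that vanish away from the nullcone of $V_x$, and we control such classes by restricting them to fixed loci of subtori of corank at most one.

\section{Proper models}\label{sec:models}

In this section $\Lambda$ is any subring of $\bQ$, and $\fX$ is symmetric.

We recall some facts on intersection complexes over $\Lambda$; see \cite[\S 3.3]{BBD}. Let $\cL$ be a local system of free modules on a stratum $S$, and let $i$ be the inclusion of a boundary stratum of codimension $c$ in $\overline{S}$. Then $\IC = \IC(S,\cL)$ is characterized by
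\begin{equation}\label{eq:IC}
\cH^k(i^* \IC) = 0 \quad (k \geq c), \qquad \cH^k(i^! \IC) = 0 \quad (k \leq c).
\end{equation}
The perverse sheaf $\IC[\dim S]$ has no non-zero subobject or quotient supported on a proper closed subset of $\overline{S}$, and its endomorphisms are those of $\cL$. The conditions \eqref{eq:IC} are not self-dual. Put
\[
\IC^+(S, \cL) = (\bD\, \IC(S, \cL^{\vee}))[-2 \dim S].
\]
By the universal coefficient theorem, $\cH^k(i^* \IC^+)$ vanishes for $k > c$ and is torsion for $k = c$. There is a canonical map $\mathrm{can} \colon \IC \to \IC^+$ extending the identity of $\cL$. For the constant sheaf on the open stratum $X^{\circ}$, we write $\IC_X$ and $\IC_X^+$.

Let $\cN_x \subset V_x$ be the nullcone. Let $i$ be the inclusion of the stratum through $x$, and let $j$ be the inclusion of its complement near $x$. The chart \eqref{eq:slice} and the scaling action on $V_x$ identify the cohomology of the stalks at $x$ of $i^! h_* \Lambda \to h_* \Lambda \to j_* j^* h_* \Lambda$ with
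\begin{equation}\label{eq:stalks}
\H^{\bullet}_{G_x}(V_x, V_x \setminus \cN_x) \to \H^{\bullet}(BG_x) \to \H^{\bullet}_{G_x}(V_x \setminus \cN_x).
\end{equation}

The following estimate underlies the smallness results of \cite{MR19, Hen24, BDIKP}.

\begin{lem}\label{lem:null}
Let $H$ be a reductive group with maximal torus $A$, and let $V$ be a representation of $H$ whose weights are stable under $\chi \mapsto -\chi$. Then its nullcone $\cN$ satisfies
\[
2 \codim_V \cN \geq \dim V + \dim V^A - \dim H + \dim A.
\]
\end{lem}

\begin{proof}
By the Hilbert--Mumford criterion, $\cN$ is a finite union of sets $H^{\circ} \cdot V^{\mu > 0}$ with $\mu$ a generic cocharacter of $A$. The subspace $V^{\mu>0}$ has dimension $(\dim V - \dim V^A)/2$. It is stable under a Borel subgroup, which has codimension $(\dim H - \dim A)/2$.
\end{proof}

We say that $\fX$ \textit{has stable points} if there is a central torus $Z \subset G$, acting trivially on $U$, which is the identity component of the stabilizer of a general point of $U$.

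\begin{lem}\label{lem:costalk}
Assume that $\fX$ has stable points. Then $V_x = 0$ for $x \in X^{\circ}$. If $i$ is the inclusion of a stratum of codimension $c > 0$, then $\cH^k(i^! h_* \Lambda)$ vanishes for $k \leq c$ and is torsion-free for $k = c+1$.
\end{lem}

\begin{proof}
The stratum of $x$ has codimension $c = \dim V_x \GIT G_x \leq \dim V_x - \dim G_x + \dim Z$. Lemma \ref{lem:null} therefore gives
\[
2 \codim \cN_x - c \geq \dim V_x^{A_x} + \dim A_x - \dim Z.
\]
If $V_x \neq 0$, the right-hand side is positive, because $Z$ acts trivially on $V_x$. For $x \in X^{\circ}$ the left-hand side is zero, so $V_x = 0$. The first group in \eqref{eq:stalks} vanishes in degrees below $2 \codim \cN_x$. In that degree it embeds in the free module on the top-dimensional components of $\cN_x$. This gives the second claim.
\end{proof}

\begin{rmk}\label{rmk:range}
Suppose that $\fX$ has stable points and that $X \setminus X^{\circ}$ has codimension at least $c$. By \eqref{eq:IC} and Lemma \ref{lem:costalk}, the restriction maps $\IH^k(X) \to \H^k(X^{\circ})$ and $\H^k(\fX) \to \H^k(h^{-1}(X^{\circ}))$ are isomorphisms for $k < c$.
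\end{rmk}

\begin{defin}\label{defin:model}
A \textit{proper model} of degree $r \in \Lambda$ consists of the following data.
\begin{enumerate}
\item A smooth connected Deligne--Mumford stack $\fY$ whose stabilizers have order invertible in $\Lambda$.
\item A morphism $f \colon \fY \to \fX$ such that $\pi = h \circ f$ is proper and surjective.
\item A class $\eta \in \H^{2e}(\fY, \Lambda)$, where $e = \dim \fY - \dim X$, whose integral over a general fibre of $\pi$ is $r$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop:factor}
Assume that $\fX$ has stable points and a proper model of degree $r$. Then there are morphisms
\[
\IC_X \xrightarrow{\ \mathrm{can}\ } \IC_X^+ \xrightarrow{\ a\ } h_* \Lambda \xrightarrow{\ b\ } \IC_X
\]
such that $b \circ a \circ \mathrm{can}$ and $\mathrm{can} \circ b \circ a$ are multiplication by $r$. In particular, if $r$ is invertible, then $\IC_X \cong \IC_X^+$ is a direct summand of $h_* \Lambda$.
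\end{prop}

\begin{proof}
Over $X^{\circ}$, let $a$ be the unit $\Lambda \to h_* \Lambda$. We extend it over one stratum at a time. The obstruction to extending it over a stratum of codimension $c$, with inclusion $i$, lies in
\[
\Hom(i^* \IC_X^+, \, i^! h_* \Lambda [1]).
\]
The source lies in degrees $\leq c$ and is torsion in degree $c$. By Lemma \ref{lem:costalk}, the target lies in degrees $\geq c$ and is torsion-free in degree $c$. So this group vanishes, and $a$ exists.

The coarse space of $\fY$ is an oriented $\Lambda$-homology manifold, proper over $X$. Hence $\bD \pi_* \Lambda \cong \pi_* \Lambda[2 \dim \fY]$. The dual of $f^* \circ a \colon \IC_X^+ \to \pi_* \Lambda$ is thus a morphism $\pi_* \Lambda[2e] \to \IC_X$. Over a dense open subset it is integration along the fibres. Let $b$ be the composite
\[
h_* \Lambda \xrightarrow{\ f^*\ } \pi_* \Lambda \xrightarrow{\ \eta\ } \pi_* \Lambda[2e] \to \IC_X.
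\]
Then $b \circ a$ is generically multiplication by $r$. This proves the claim, since all endomorphisms of $\IC_X$ and of $\IC_X^+$ are scalars.
\end{proof}

Over $\bQ$, the use of a cosupport condition to construct $a$ goes back to Kiem \cite{Kie04} and Kiem--Woolf \cite{KW}. We now construct proper models. For vector bundles, the model below is a moduli space of parabolic bundles with small weights, which is used with rational coefficients in \cite{FST}.

Let $B \supset T$ be a Borel subgroup. The \textit{torsion index} $t(G/Z)$ is the least positive integer that is the integral over $G/B$ of a class coming from $\H^{\bullet}(B(T/Z), \bZ)$. It divides $|W|$, and its prime factors are the torsion primes of $G/Z$ \cite{Dem73}.

\begin{prop}\label{prop:flag}
Assume that $\fX$ has stable points, and that $|\pi_0(T_u)|$ is invertible in $\Lambda$ for all $u \in U$. Then there is an open substack $\fY \subset [(U \times G/B)/(G/Z)]$, containing the preimage of $X^{\circ}$, and a morphism $f \colon \fY \to \fX$ over $X$, which satisfy {\upshape(i)} and {\upshape(ii)} of Definition \ref{defin:model}. They can be completed to a proper model of degree $t(G/Z)$.
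\end{prop}

\begin{proof}
Choose a character $\theta$ of $T/Z$ that defines an ample line bundle on $G/B$ and is non-trivial on each of the finitely many tori $T_u^{\circ} \neq Z$. Let $(U \times G/B)^{\mathrm{ss}}$ be the semistable locus for this line bundle, relative to $X$. Its GIT quotient $Y$ is projective over $X$.

A closed orbit in the semistable locus has a reductive stabilizer contained in a Borel subgroup. It therefore contains a point $(u, B)$ whose stabilizer is $T_u$. Semistability forces a power of $\theta$ to be trivial on $T_u$, so $T_u^{\circ} = Z$. Thus the closed orbits have maximal dimension, and every semistable orbit is closed. It follows that
\[
\fY = [(U \times G/B)^{\mathrm{ss}}/(G/Z)]
\]
is a smooth separated Deligne--Mumford stack with coarse space $Y$ and with stabilizers of the form $\pi_0(T_u)$. It is an open substack of $[U/(B/Z)]$. A splitting of $T \to T/Z$ gives a splitting of $B \to B/Z$, and hence a morphism $f \colon \fY \to [U/G]$.

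For $x \in X^{\circ}$, the fibre of $U \to X$ is the single orbit $G/G_x$ by Lemma \ref{lem:costalk}, and $G_x/Z$ is finite. So all points over $x$ are semistable, and the fibre of $\fY$ is $[(G/B)/(G_x/Z)]$. Every element of $G_x/Z$ has a fixed point on $G/B$, so the order of this group is invertible in $\Lambda$. We take for $\eta$ a unit multiple of a class realizing the torsion index.
\end{proof}

\section{Key technical lemma}

In this section and the next, $\fX$ is symmetric and $\Lambda = \bZ[1/N]$. Fix $x \in X$. We write $H = G_x$, and we drop the index from $A_x$, $V_x$, $\cN_x$, $R_x$ and $\varepsilon_x$. We may assume that $H$ is the stabilizer of a point $u \in U$ and that $A \subset T$. We first record what is gained by inverting $N$.

\begin{lem}\label{lem:primes}
\leavevmode
\begin{enumerate}
\item The order of $W_x$ is invertible in $\Lambda$. Hence $\H^{\bullet}(BH, \Lambda) = R^{W_x}$.
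\item Each non-zero weight of $A$ on $V$ is a primitive character times a unit of $\Lambda$.
\item If $x$ is relevant, then $L_x = \{ \sum_{w \in W_x} w(\varepsilon \phi) : \phi \in R \}$. This is a submodule of $R^{W_x}$, and $R/L_x$ is torsion-free.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group $\Nm_H(A)/\Ce_H(A)$ is a subquotient of $W$. Suppose that $s \in \Ce_H(A)$ has prime order $p$ modulo $A$. Then $s$ is semisimple, so it lies in a maximal torus of the connected group $\Ce_G(A)$. After translating $u$, we may assume that this torus is $T$. Now $s \in T_u$ and $T_u^{\circ} = A$, so $p \mid N$.

(ii) A non-zero weight $\chi$ is the restriction of a weight $\chi'$ of $T_u$ on the tangent space of $U$ at $u$. By the slice theorem for the maximal compact subgroup of $T$, some point $u'$ near $u$ has $T_{u'} = \ker \chi'$. The group $\pi_0(\ker \chi)$ embeds in $\pi_0(T_{u'})$, and its order is the divisibility of $\chi$.

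(iii) The group $W_x$ acts on $\varepsilon$ through a sign character, so the first claim follows from (i) by averaging. Write $\varepsilon = e/\Delta$ as in its definition. The sum of $w(e\phi/\Delta)$ over the Weyl group of $H^{\circ}$ is a divided difference of $e\phi$, so it lies in $R$. Hence $L_x \subset R^{W_x}$. Finally, suppose that $\psi \in R$ and $k \psi = \varepsilon \phi \in L_x$ for an integer $k>0$. Then $\psi$ is invariant and $k \psi \Delta = e \phi$. By (ii), $e$ is non-zero modulo every prime of $\Lambda$. So $k$ divides $\phi$, and $\psi \in L_x$.
\end{proof}

The next lemma will show that the summands in Theorem \ref{thm:main} exhaust $h_* \Lambda$.

\begin{lem}\label{lem:key}
Let $\psi \in \H^{\bullet}(BH, \Lambda)$ be a class that vanishes in $\H^{\bullet}_H(V \setminus \cN, \Lambda)$. If $x$ is not relevant, then $\psi = 0$. If $x$ is relevant, then $\psi \in L_x$.
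\end{lem}

\begin{proof}
For a subtorus $A' \subset A$, the morphism $V^{A'} \GIT \Ce_H(A')^{\circ} \to V \GIT H$ is finite by \cite{Lun75}. Since it commutes with scaling, $\cN \cap V^{A'}$ is the nullcone of $\Ce_H(A')^{\circ}$ acting on $V^{A'}$.

Taking $A' = A$ gives $\cN \cap V^A = 0$. If $x$ is not relevant, then $V \setminus \cN$ therefore contains an $A$-fixed point. Restricting to this point shows that $\psi$ vanishes in $R$, so $\psi = 0$ by Lemma \ref{lem:primes}(i).

Now let $x$ be relevant. For a primitive character $\chi$ of $A$, put $A' = \ker \chi$, $V' = V^{A'}$ and $H' = \Ce_H(A')^{\circ}$. The weights of $V'$ and the roots of $H'$ are those of $V$ and $H^{\circ}$ that are proportional to $\chi$. So the exponent of $\chi$ in $\varepsilon$ is
\[
m_{\chi} = \tfrac{1}{2} (\dim V' - \dim H' + \dim A).
\]
By Lemma \ref{lem:null}, the codimension of $\cN \cap V'$ in $V'$ is at least $m_{\chi}$. Write $A = A' \times \bG_m$, with $\chi$ the second projection. Since $A'$ acts trivially on $V'$, the map $R \to \H^{\bullet}_A(V' \setminus \cN)$ is obtained from
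\[
\Lambda[\chi] \to \H^{\bullet}_{\bG_m}(V' \setminus \cN)
\]
by tensoring with the free module $\H^{\bullet}(BA')$. The displayed map is injective in degrees less than $2 m_{\chi}$. Hence $\chi^{m_{\chi}}$ divides $\psi$ whenever $m_{\chi} > 0$.

This holds for all $\chi$, so $\psi/\varepsilon$ is a polynomial with rational coefficients. A positive multiple of $\psi$ therefore lies in $L_x$, and Lemma \ref{lem:primes}(iii) gives $\psi \in L_x$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first split off the summand attached to one stratum. For a graded local system $\cM$ on $S$, we write $\IC(S, \cM)$ for $\bigoplus_k \IC(S, \cM^k)[-k]$.

\begin{prop}\label{prop:summand}
Let $S$ be a relevant stratum. Then there are morphisms
\[
\IC(S, \cL_S) \xrightarrow{\ \Phi_S\ } h_* \Lambda \xrightarrow{\ \rho_S\ } \IC(S, \cL_S)
\]
such that, on cohomology sheaves over $S$, the map $\Phi_S$ is the inclusion of $\cL_S$ and $\rho_S \circ \Phi_S$ is the identity. Moreover, the monodromy group of $\cL_S$ has order dividing $|W|$, and $\mathrm{can} \colon \IC(S, \cL_S^k) \to \IC^+(S, \cL_S^k)$ is invertible.
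\end{prop}

\begin{proof}
Take $x \in S$, and let $u$, $H$, $A$, $V$, $R$ and $\varepsilon$ be as in the previous section.

\textit{Step 1: the fixed locus.}
Put $M = \Ce_G(A)$, and let $U_A$ be the connected component of $U^A$ containing $u$. Let
\[
h_A \colon \fX_A = [U_A/M] \to X_A = U_A \GIT M, \qquad \gamma \colon X_A \to X
\]
be the natural maps. By \cite{Lun75}, $\gamma$ is finite, and a point of $U_A$ has a closed $M$-orbit if and only if it has a closed $G$-orbit. At such a point, the normal space to the $M$-orbit in $U_A$ is the $A$-fixed part of the normal space to the $G$-orbit. So $\fX_A$ is symmetric.

All maximal tori of $H$ are conjugate, and $V^A = 0$. Hence the $A$-fixed locus in the chart \eqref{eq:slice} at any point of $S$ is
\[
\Nm_G(A)/\Nm_H(A) \times \bA^s.
\]
Its quotient by $M$ is a disjoint union of copies of $\bA^s$, which $\Nm_G(A)/M$ permutes transitively. It follows that $\widetilde{S} = \gamma^{-1}(S)$ is open and dense in $X_A$, and that $\widetilde{S} \to S$ is a connected finite \'etale cover. The stabilizer of $U_A$ in $\Nm_G(A)/M$ acts transitively on its fibres. So the cover is Galois, of degree dividing $|W|$. Over $\widetilde{S}$, the map $h_A$ is a gerbe with stabilizer $\Ce_H(A)$, and $\Ce_H(A)/A \subset W_x$ has invertible order.

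In particular, the stack $\overline{\fX}_A = [U_A/(M/A)]$ has stable points. The torsion index of $M/A$ divides $|W|$. By Propositions \ref{prop:factor} and \ref{prop:flag}, the complex $\IC_{X_A} \cong \IC^+_{X_A}$ is a direct summand of the pushforward of the constant sheaf from $\overline{\fX}_A$.

The restriction $\H^2(BM, \Lambda) \to \H^2(BA, \Lambda)$ is surjective: extend a character of $A$ to $T$ and average it over the Weyl group of $M$. The Leray--Hirsch theorem for the $A$-gerbe $\fX_A \to \overline{\fX}_A$ then shows that $\IC_{X_A} \otimes R$ is a direct summand of $h_{A *} \Lambda$, and is all of it over $\widetilde{S}$. A finite pushforward preserves the conditions \eqref{eq:IC}. We conclude that
\begin{equation}\label{eq:M}
\IC(S, \cM), \qquad \text{where } \cM = \gamma_* \Lambda_{\widetilde{S}} \otimes R,
\end{equation}
is a direct summand of $\gamma_* h_{A *} \Lambda$, and is all of it over $S$. We also have $\IC(S, \cM^k) \cong \IC^+(S, \cM^k)$.

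\textit{Step 2: induction and restriction.}
We use the Hall induction of \cite{Hen24, BDIKP}. Choose a cocharacter $\lambda$ of $A$ with $U^{\lambda} = U^A$ and $\Ce_G(\lambda) = M$. Let $P \subset G$ be the associated parabolic subgroup, and put
\[
U^+ = \{ v \in U : \textstyle\lim_{t \to 0} \lambda(t) v \in U_A \}.
\]
This is a smooth subvariety of $U$. It is closed because $U$ is affine over $X$. We obtain a correspondence $\fX_A \leftarrow [U^+/P] \to \fX$ of smooth stacks over $X$, whose second map is proper and representable. Pullback followed by the Gysin map defines
\[
\Ind \colon \gamma_* h_{A *} \Lambda [-2 \kappa] \to h_* \Lambda, \qquad \kappa = \dim \fX - \dim [U^+/P].
\]
Pullback along $\fX_A \to \fX$ defines $\Res \colon h_* \Lambda \to \gamma_* h_{A *} \Lambda$.

We compute both maps on the stalk at $x$; the computation is the same at every point of $S$. The stalk $\cM_x$ is a sum of copies of $R$, one for each point of $\gamma^{-1}(x)$. Each component of $\Res$ is the inclusion $R^{W_x} \subset R$.

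The stack $[U^+/P]$ is a component of the stack of maps $[\bA^1/\bG_m] \to \fX$, so it can be computed in the chart $[(\bA^s \times V)/H]$; see \cite[\S 1.4]{HL14}. The branch attached to a point of $\gamma^{-1}(x)$ is
\[
[(\bA^s \times V^{\mu > 0})/P_H(\mu)],
\]
where $\mu$ is an $\Nm_G(A)$-conjugate of $\lambda$ and $P_H(\mu) \subset H$ is its attracting subgroup. By the choice of $\lambda$, we have $V^{\mu} = 0$ and $\Ce_H(\mu) = \Ce_H(A)$. The localization formula on $H/P_H(\mu)$ shows that $\Ind$ is given on the corresponding copy of $R$ by
\[
\phi \mapsto \pm \sum_{w \in \Nm_H(A)/\Ce_H(A)} w(\varepsilon \phi).
\]
By Lemma \ref{lem:primes}, its image is $L_x$.

\textit{Step 3: splitting.}
On cohomology sheaves over $S$, we have found a surjection $\Ind \colon \cM^{k - 2\kappa} \to \cL_S^k$ and an injection $\Res \colon \cL_S^k \to \cM^k$. The cokernel of the latter is torsion-free by Lemma \ref{lem:primes}(iii). All these local systems are representations of the Galois group of $\widetilde{S} \to S$, whose order is invertible. By averaging, the first map has a section $\sigma$ and the second has a retraction $\tau$. Using the summand \eqref{eq:M}, we set
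\[
\Phi_S = \Ind \circ\, \IC(\sigma), \qquad \rho_S = \IC(\tau) \circ \Res.
\]
These maps have the required properties. The last two claims hold because $\cL_S^k$ is a direct summand of $\cM^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\cA = \bigoplus_S \IC(S, \cL_S)$, where $S$ runs over the relevant strata. Let $\Phi \colon \cA \to h_* \Lambda$ and $\rho \colon h_* \Lambda \to \cA$ have components $\Phi_S$ and $\rho_S$. We have
\[
{}^p\cH^k(\cA) = \bigoplus_S \IC(S, \cL_S^{k - \dim S})[\dim S].
\]
There are no non-zero maps between the summands attached to different strata, and an endomorphism of a summand is determined by its restriction to $S$. So $\rho \circ \Phi$ induces the identity on every ${}^p\cH^k(\cA)$, and is invertible. Thus $h_* \Lambda \cong \cA \oplus \cC$, with $\Phi$ the inclusion of the first summand.

The cohomology sheaves of $\cC$ are locally constant on the Luna strata. Suppose that $\cC \neq 0$. Let $S$ be a stratum of maximal dimension on which $\cC$ is non-zero, and take $x \in S$. Near $x$, the complex $\cC$ is supported on $S$. By \eqref{eq:stalks}, every class in $\H^{\bullet}(\cC_x) \subset \H^{\bullet}(BG_x)$ therefore vanishes on $V_x \setminus \cN_x$. By Lemma \ref{lem:key}, $S$ is relevant and $\H^{\bullet}(\cC_x) \subset L_x$. But $L_x$ lies in the image of $\Phi$, which meets $\H^{\bullet}(\cC_x)$ only in zero. This is a contradiction, so $\Phi$ is an isomorphism.

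The stalks of the summands of $\cA$ are direct summands of $R_x^{W_x}$. Hence they are free and concentrated in even degrees. Compatibility with duality is the isomorphism $\IC \cong \IC^+$ of Proposition \ref{prop:summand}.

Finally, let $\bF$ be a field in which $N$ is invertible. The complex $\IC(S, \cL_S^k) \otimes_{\Lambda} \bF$ satisfies the first condition in \eqref{eq:IC}. So does $\IC(S, (\cL_S^k)^{\vee}) \otimes_{\Lambda} \bF$, which is its dual shifted by $[-2\dim S]$. Hence $\IC(S, \cL_S^k) \otimes_{\Lambda} \bF$ also satisfies the second condition, and equals $\IC(S, \cL_S^k \otimes \bF)$. Since $h_* \bF = h_* \Lambda \otimes_{\Lambda} \bF$, the isomorphism holds over $\bF$. The local systems $\cL_S^k \otimes \bF$ are semisimple by Maschke's theorem.
\end{proof}

\begin{rmk}
In contrast with \cite{Kin24}, symmetry cannot be dropped. Let $G = \{t_1 t_2 t_3 = 1\} \subset \bG_m^3$ act on $(\bC^2)^3$ by scaling the three factors. Then $N = 1$, and $X$ is the Segre cone over $(\bP^1)^3$. The hyperplane class gives a map $\H^2((\bP^1)^3, \bZ) \to \H^4((\bP^1)^3, \bZ)$ of determinant $\pm 2$. So the intersection complex of $X$ over $\bF_2$ has a non-zero stalk in degree $3$ at the vertex. It cannot be a summand of $h_* \bF_2$, whose stalks lie in even degrees.
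\end{rmk}

\section{Applications}

Let $C$ be a smooth projective curve of genus $g \geq 2$, with a point $c \in C$. For $d \in \pi_1(G)$, let $\fX$ be the stack of semistable $G$-bundles of degree $d$ on $C$. It is smooth and connected, it contains stable bundles, and its good moduli space $X$ is a projective variety \cite{Ram75, Ram96}. We check that our hypotheses hold.

Write $\fX = [U/G]$, where $U$ parametrizes bundles $E$ with a frame at $c$. An endomorphism of the semistable bundle $\ad E$ has constant rank. So an automorphism of $E$ that is trivial at $c$ is central, hence trivial. Thus $U$ is an algebraic space. It is affine over $\fX$, hence over $X$, and so it is a variety with good quotient $X$. The stack $\fX$ has stable points, with $Z = Z(G)^{\circ}$.

At a polystable bundle $E$, the normal space to the orbit is $\H^1(C, \ad E)$. Its $\chi$-weight space has dimension
\[
(g-1) \operatorname{rank} (\ad E)_{\chi} + \dim (\operatorname{Lie} G_x)_{\chi},
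\]
because the summand $(\ad E)_{\chi}$ has degree zero. Both terms are invariant under $\chi \mapsto -\chi$, so $\fX$ is symmetric.

\subsection{Moduli of vector bundles}

\begin{thm}\label{thm:vb}
Let $X$ be the moduli space of semistable vector bundles of rank $n$ and degree $d$ on $C$, and put $m = \gcd(n, d)$.
\begin{enumerate}
\item The torsion of $\IH^{\bullet}(X, \bZ)$, and that of the stalks of $\IC_X$, is killed by $m$.
\item The cokernel of the map $\IH^k(X, \bZ) \to \Hom(\IH^{2 \dim X - k}(X, \bZ), \bZ)$ given by the intersection pairing is killed by $m$.
\item There is a homomorphism $\H^{\bullet}(\fX, \bZ) \to \IH^{\bullet}(X, \bZ)$ whose cokernel is killed by $m$.
\item If $(n-1)(g-1) \geq 3$, then $\IH^3(X, \bZ)$ contains an element of order $m$.
\end{enumerate}
\end{thm}

\begin{proof}
Each group $T_u$ is the group of units of the algebra of endomorphisms of $E$ that are diagonal at $c$. So it is connected, and Proposition \ref{prop:flag} applies with $\Lambda = \bZ$. The stack $\fY$ is then a smooth projective variety.

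The open stratum $X^{\circ}$ is the stable locus, over which $h$ is a $\bG_m$-gerbe. This gerbe carries vector bundles of weight one with fibres $E_c$ and $\H^0(C, E(kc))$ for $k \gg 0$. Their ranks are $n$ and $d + n(k+1-g)$. Hence the Brauer class of the gerbe over $\bC(X)$ has index dividing $m$, and it splits over an extension of degree dividing $m$. Over this extension, the generic fibre of $\fY \to X$ is the variety of full flags in a vector space, so it has a rational point. The generic fibre thus has a zero-cycle of degree $m$. Taking for $\eta$ the class of its closure, we obtain a proper model of degree $m$.

We apply Proposition \ref{prop:factor}. Multiplication by $m$ on $\IH^{\bullet}(X, \bZ)$ factors through $\H^{\bullet}(\fX, \bZ)$, which is torsion-free by \cite{AB83} or Proposition \ref{prop:free}. On stalks it factors through $\H^{\bullet}(BG_x, \bZ)$, which is torsion-free because $G_x$ is a product of general linear groups. This proves (i) and (iii). By Verdier duality, $\H^k(X, \IC_X^+)$ surjects onto $\Hom(\IH^{2 \dim X - k}(X, \bZ), \bZ)$, and the pairing is induced by $\mathrm{can}$. So (ii) follows from $\mathrm{can} \circ b \circ a = m$.

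We prove (iv). The locus of direct sums of two bundles of ranks $n_1$ and $n_2$ has codimension at least $2 n_1 n_2 (g-1) - 1 \geq 5$ in $X$. By Remark \ref{rmk:range}, the Leray spectral sequence of the gerbe gives an exact sequence
\[
\H^2(\fX, \bZ) \to \H^2(B\bG_m, \bZ) \to \IH^3(X, \bZ).
\]
By \cite[\S\S 2, 7]{AB83}, the group $\H^2(\fX, \bZ)$ is generated by products of classes of degree one, by $c_1(E_c)$, and by $c_1(\det R\Gamma(C, E))$. Their images in $\H^2(B\bG_m, \bZ) = \bZ$ are $0$, $n$ and $d + n(1-g)$. So $\bZ/m$ embeds in $\IH^3(X, \bZ)$.
\end{proof}

\begin{rmk}
The class in (iv) is the topological form of the Brauer class studied by Balaji, Biswas, Gabber and Nagaraj \cite{BBGN}. Parts (i) and (iv) together say that its order is the exponent of the whole torsion subgroup, in all degrees.
\end{rmk}

The same argument gives an integral version of the results of \cite{MR19} on quiver moduli.

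\begin{cor}\label{cor:quiver}
Let $X$ be the moduli space of semistable representations of a quiver with dimension vector $(d_i)$, and put $m = \gcd(d_i)$. Assume that a stable representation exists, and that the Euler form is symmetric on the dimension vectors of the same slope as $(d_i)$. Then $m$ kills the torsion and the odd-degree part of $\IH^{\bullet}(X, \bZ)$.
\end{cor}

\begin{proof}
Take $G = \prod_i \GL_{d_i}$, acting on the space $U$ of semistable representations. For stable $E$ and $F$ of the given slope we have $\dim \Ext^1(E,F) = \dim \Ext^1(F,E)$, so $\fX$ is symmetric. As above, the groups $T_u$ are connected. The gerbe over the stable locus carries bundles of weight one and rank $d_i$, so there is a proper model of degree $m$. We conclude by Propositions \ref{prop:factor} and \ref{prop:free}.
\end{proof}

\subsection{Moduli of principal bundles}

A prime $p$ is \textit{very good} for $G$ if it divides no coefficient of the highest root of any simple factor, and does not divide $n+1$ for any factor of type $A_n$. Thus every odd prime is very good in types $B$, $C$ and $D$, and every prime $p \geq 7$ is very good in the exceptional types. A very good prime is not a torsion prime of $G$, of $G/Z$, or of a Levi subgroup. It does not divide the order of the centre of the simply connected cover of $[G,G]$.

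\begin{thm}\label{thm:G}
Let $X$ be the moduli space of semistable $G$-bundles of degree $d$ on $C$.
\begin{enumerate}
\item The decomposition of Theorem \ref{thm:main} holds over $\bZ[1/|W|]$.
\item Let $p$ be very good for $G$, and take $\Lambda = \bZ_{(p)}$. Then $\IC_X \cong \IC_X^+$ is a direct summand of $h_* \bZ_{(p)}$, and its stalks are free. The module $\IH^{\bullet}(X, \bZ_{(p)})$ is free, and its intersection pairing is perfect.
\item Let $p$ be a torsion prime of the adjoint group $G_{\mathrm{ad}}$. If $d = 0$ and $g$ is large, then $\IH^{\bullet}(X, \bZ)$ has $p$-torsion.
\end{enumerate}
\end{thm}

For simple $G$, every prime falls under (ii) or (iii), except $p = 3$ in type $G_2$. We leave that case open.

\begin{proof}
We first show that a very good prime $p$ does not divide $|\pi_0(T_u)|$. It suffices to show that every $s \in T_u$ of $p$-power order lies in $T_u^{\circ}$. Since $p$ is very good, $\Ce_G(s)$ is a Levi subgroup $M$; see \cite{Ste75}. The element $s$ is the value, at the frame, of an automorphism of $E$ of finite order. View this automorphism as an equivariant map $E \to G$. By continuity, all its values are conjugate to $s$. The preimage of $s$ is then a reduction of $E$ to $M$ containing the frame. The centre of $M$ acts by automorphisms of this reduction, so $Z(M) \subset T_u$. Finally, $\pi_0(Z(M))$ is a quotient of $\pi_0(Z(G))$, so its order is prime to $p$. Hence $s \in Z(M)^{\circ} \subset T_u^{\circ}$.

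Every prime not dividing $|W|$ is very good. So $N$ and $|W|$ have the same prime factors, which proves (i).

For (ii), the integer $t(G/Z)$ is prime to $p$. Propositions \ref{prop:factor} and \ref{prop:flag} show that $\IC_X \cong \IC_X^+$ is a direct summand of $h_* \bZ_{(p)}$. So $\IH^{\bullet}(X, \bZ_{(p)})$ is free by Proposition \ref{prop:free}, and the pairing is perfect by Verdier duality.

For the stalks, we use Borel's criterion \cite{Bor61}: the classifying space of a connected reductive group has no $p$-torsion in its cohomology if and only if every elementary abelian $p$-subgroup lies in a torus. A cyclic or elementary abelian $p$-subgroup of $G_x$ lies in a maximal torus of $G$. By the first paragraph, it lies in a torus of $G_x$. Hence $p \nmid |\pi_0(G_x)|$, and $\H^{\bullet}(BG_x, \bZ_{(p)})$ is free. The stalk of $\IC_X$ at $x$ is a direct summand of it.

For (iii), consider the stack $[U/G_{\mathrm{ad}}]$. It is symmetric, has stable points, and has good moduli space $X$. If $G_x \neq Z(G)$, then $G_x$ acts non-trivially on $\ad E$. So $\dim V_x \geq g-1$, and the stratum of $x$ has codimension at least $g - 1 - \dim G$. Thus $[U/G_{\mathrm{ad}}] \to X$ is an isomorphism over $X^{\circ}$. By Remark \ref{rmk:range},
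\[
\IH^k(X, \bZ) \cong \H^k([U/G_{\mathrm{ad}}], \bZ) \qquad \text{for } k < g - 1 - \dim G.
\]
The trivial bundle gives a $G_{\mathrm{ad}}$-fixed point of $U$. So the right-hand side has $\H^k(BG_{\mathrm{ad}}, \bZ)$ as a direct summand, and this group has $p$-torsion for some $k$ independent of $g$.
\end{proof}

\appendix

\section{Torsion-freeness for the moduli stacks}

For vector bundles, the following statement is due to Atiyah and Bott \cite{AB83}. Their method gives the other cases as well.

\begin{prop}\label{prop:free}
Let $\fX$ be the stack of semistable $G$-bundles of degree $d$ on $C$. If $p$ is very good for $G$, or if $G = \GL_n$ and $p$ is any prime, then $\H^{\bullet}(\fX, \bZ)$ has no $p$-torsion. For a stack of semistable quiver representations, the integral cohomology is torsion-free and concentrated in even degrees.
\end{prop}

\begin{proof}
We write $P(-, \bF)$ for the Poincar\'e series over a field $\bF$. The stack $\Bun$ of all $G$-bundles of degree $d$ has the homotopy type of $\Map^d(C, BG)$. This space fibres over $BG$, and the fibre is a principal fibration over $G^{2g}$ with fibre the loop space component $\Omega_0 G$. The spaces $BG$, $G$ and $\Omega_0 G$ have no $p$-torsion in their cohomology. So, coefficientwise,
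\[
P(\Bun, \bF_p) \leq P(BG, \bQ) \, P(G, \bQ)^{2g} \, P(\Omega_0 G, \bQ) = P(\Bun, \bQ),
\]
where the equality is in \cite[\S\S 2, 10]{AB83}. The reverse inequality always holds, so the two series agree.

A Harder--Narasimhan stratum of $\Bun$ has the cohomology of a stack $[U_M/M]$ of semistable bundles for a Levi subgroup $M$. The torus $Z(M)^{\circ}$ acts trivially on $U_M$. It acts on the normal bundle of the stratum through restrictions of roots $\alpha$ that are not roots of $M$.

These restrictions are non-zero modulo $p$. This is clear for $\GL_n$. In general, choose a simple root outside $M$ that occurs in $\alpha$. Its coefficient is smaller than $p$ in absolute value, and a prime-to-$p$ multiple of the corresponding fundamental coweight is a cocharacter of $Z(M)^{\circ}$.

Write $T = Z(M)^{\circ} \times T'$. Since $p$ is not a torsion prime of $M$, the ring $\H^{\bullet}_M(U_M, \bF_p)$ injects into
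\[
\H^{\bullet}_T(U_M, \bF_p) = \H^{\bullet}(BZ(M)^{\circ}, \bF_p) \otimes \H^{\bullet}_{T'}(U_M, \bF_p).
\]
Modulo classes of positive degree in the second factor, the Euler class of the normal bundle is the product of its weights, which is a non-zero polynomial. So the Euler class is not a zero divisor. The stratification is therefore perfect over $\bF_p$, and likewise over $\bQ$. This gives
\[
\sum_{\mathcal{S}} t^{2 \codim \mathcal{S}} \bigl( P(\mathcal{S}, \bF_p) - P(\mathcal{S}, \bQ) \bigr) = P(\Bun, \bF_p) - P(\Bun, \bQ) = 0,
\]
where $\mathcal{S}$ runs over the strata. Each term has non-negative coefficients, so each term vanishes. The open stratum $\fX$ thus has no $p$-torsion.

For a quiver, the stack of all representations has the cohomology of $B(\prod_i \GL_{d_i})$. The central weights on the normal bundles of its Harder--Narasimhan strata \cite{Rei03} have the form $t_a t_b^{-1}$, so they are primitive. The same argument applies for every $p$. It also shows that the cohomology of the semistable locus is a quotient of that of $B(\prod_i \GL_{d_i})$, and hence lies in even degrees.
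\end{proof}

\end{document}
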